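\documentclass[a4paper,10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\me}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\X}{\mathcal{X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Exponentially small splitting of the length spectrum of algebraic billiard tables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The billiard trajectories that go once around a convex table in $q$ bounces have lengths that agree to all orders in $1/q$. Mart\'in, Ram\'irez-Ros and Tamarit-Sariol conjectured from numerical experiments that the difference of these lengths generically behaves like $q^{-3}\me^{-rq}$ times a constant or oscillating factor. We prove a formula of this form for every non-elliptic algebraic table of positive curvature. The exponent is given by the complex singularities of the Lazutkin parametrization, and the factor is a trigonometric sum of Stokes constants. We prove that these constants are non-zero for a generic curve of any degree. For such tables we also obtain, for all large $q$, an exponential lower bound for the difference and a uniform bound for the number of trajectories.
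\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Splitting of the length spectrum near the boundary}

Let $\gamma\subset\R^2$ be a regular analytic closed convex curve with curvature $\kappa>0$. A \emph{$q$-trajectory} is a closed billiard trajectory that makes $q$ bounces and one counterclockwise turn around $\gamma$. By Birkhoff's theorem there are at least two of them for each $q\ge3$. Let $\Delta_q$ be the difference between the largest and the smallest of their lengths. For an ellipse $\Delta_q=0$. In general $\Delta_q$ measures the break-up of the invariant curve with rotation number $1/q$.

For large $q$ the natural coordinate on $\gamma$ is the Lazutkin parameter
\[
x=\Lambda^{-1}\int\kappa^{2/3}\dd s\in\R/\Z,\qquad \Lambda=\oint_\gamma\kappa^{2/3}\dd s .
\]
We describe a chord by its ends $x$ and $x+d$. By Lazutkin's theorem \cite{Laz73} the billiard map takes the form\footnote{The usual statement is $(x,y)\mapsto(x+y+O(y^3),y+O(y^4))$. We take the increment of $x$ as the second coordinate.}
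\begin{equation}\label{eq_T}
T(x,d)=(x+d,\;d+f(x,d)),\qquad f(x,d)=O(d^4).
\end{equation}
No finite order of perturbation theory in $d$ detects $\Delta_q$, which is exponentially small \cite{MRT16a}.

Mart\'in, Ram\'irez-Ros and Tamarit-Sariol \cite{MRT16b} computed such differences in several algebraic tables. They conjectured that, in a generic axisymmetric analytic table, the difference of the lengths of the symmetric $q$-trajectories behaves like $q^{-3}\me^{-rq}$ times a constant or an oscillating function. We establish this law for algebraic tables, with or without symmetry.

We call $\gamma$ an \emph{algebraic oval} if it lies in an irreducible algebraic curve $\Gamma\subset\C\mathbb P^2$. If $\gamma$ is not an ellipse, its Lazutkin parametrization continues to a strip $|\im x|<a$ whose upper boundary contains finitely many \emph{dominant singularities}
\[
x_j=\tau_j+\ii a,\qquad j=1,\dots,N,\quad N\ge1 .
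\]
Typically they are complex inflection points of $\Gamma$. Each has a \emph{Stokes constant} $\theta_j$, which depends only on the type of the corresponding branch of $\Gamma$. The definitions are in Sections \ref{s_curve} and \ref{s_stokes}. We put
\[
S_q=\sum_{j=1}^N\theta_j\,\me^{2\pi\ii q\tau_j}.
\]

\begin{theorem}\label{thm_A}
Let $\gamma$ be an algebraic oval that is not an ellipse. Then, as $q\to\infty$,
\begin{equation}\label{eq_main}
\Delta_q=\frac{\Lambda^3}{3}\,q^{-3}\me^{-2\pi aq}\big(|S_q|+o(1)\big).
\end{equation}
There are numbers $L_q$ such that a $q$-trajectory with a vertex at $x$ has length
\begin{equation}\label{eq_length}
L_q+\frac{\Lambda^3}{6}\,q^{-3}\me^{-2\pi aq}\Big(\re\big(S_q\me^{-2\pi\ii qx}\big)+o(1)\Big).
\end{equation}
For each $s>0$ and all large $q$ with $|S_q|\ge s$, there are exactly two $q$-trajectories.
\end{theorem}

The formula gives the true size of $\Delta_q$ only if the Stokes constants do not all vanish. An \emph{isotropic line} is a line of $\C^2$ with slope $\pm\ii$. We consider the following condition.
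\begin{itemize}
\item[(G)] Every local branch of $\Gamma$ is smooth or is an ordinary cusp. No inflection or cusp has an isotropic tangent, and no cusp is tangent to the line at infinity.
\end{itemize}
A smooth curve has finitely many inflectional tangents, so (G) holds on a non-empty Zariski open set of curves of each degree.

\begin{theorem}\label{thm_B}
Let $\gamma$ be an algebraic oval that is not an ellipse and satisfies \emph{(G)}. Then every $\theta_j$ is real and non-zero. It is negative at an inflection and positive at a cusp. Moreover, there are $s,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] Among any $N$ consecutive periods there is one with $|S_q|\ge s$. Hence $\limsup q^{-1}\log\Delta_q=-2\pi a$.
\item[(ii)] For every large $q$ we have $\Delta_q\ge\me^{-Cq}$, and there are at most $C$ distinct $q$-trajectories.
\end{enumerate}
Statements \emph{(i)} and \emph{(ii)} hold without \emph{(G)} whenever some $\theta_j$ is non-zero.
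\end{theorem}

Suppose that $\gamma$ satisfies (G) and has an axis of symmetry through $x=0$. One symmetric $q$-trajectory has a vertex at $0$ and the other has a vertex at $1/(2q)+O(q^{-3})$. By \eqref{eq_length}, the signed difference of their lengths is given by \eqref{eq_main} with the real number $S_q$ in place of $|S_q|$. A single dominant singularity gives a factor of constant modulus, and a symmetric pair gives $2\theta_1\cos2\pi q\tau_1$. These are the conjectured behaviours, with $r=2\pi a$.

The conjecture in \cite{MRT16b} also relates $r$ to the Borel transform of the asymptotic series of the lengths. We do not prove that relation, and we do not treat non-algebraic tables.

\subsection{Historical remarks}

\subsubsection{Splitting of separatrices in area-preserving maps}

Complex matching for maps goes back to Lazutkin's study of the standard map, which was completed by Gelfreich \cite{Gel99}; see the survey \cite{GL01}. Our starting point is the work of Moutsinas \cite{Mou16} on the 1:3 resonance. There the splitting is encoded in a nearly periodic function. Its first Fourier coefficient is computed next to a complex singularity, where it is only polynomially small and is governed by the Stokes constant of a limit problem. Its constant term is controlled by area preservation. We apply this scheme to periodic orbits of high period.

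In \cite{Mou16} the non-vanishing of the Stokes constant is a hypothesis. It has been verified for some particular maps, for instance by Gelfreich and Sauzin \cite{GS01} for a H\'enon map. Our constant is an \'Ecalle--Voronin invariant \cite{Vor81} of a one-dimensional map, and we find its sign by the maximum principle.

\subsubsection{The length spectrum}

Marvizi and Melrose \cite{MM82} proved that $\Delta_q=O(q^{-\infty})$ for smooth tables. The length function used in Section \ref{s_split} comes from their work. The exponential upper bound for analytic tables is in \cite{MRT16a}. Koudjinan and Ram\'irez-Ros \cite{KR25} explain part of the experiments of \cite{MRT16b} by a high-order perturbation theory at fixed $q$, and they list the asymptotics for growing $q$ as an open problem. Baldom\'a, Florio, Leguil and Seara \cite{BFLS26} prove that generic analytic convex billiards are chaotic. We know of no earlier proof of an asymptotic formula for $\Delta_q$ in a fixed non-elliptic table.

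\subsubsection{Resonant caustics}

The break-up of a given resonant caustic under small perturbations is studied in \cite{RR06,PR13}. Tables that have some resonant caustic are dense \cite{KZ18}. Near ellipses, the presence of sufficiently many resonant caustics forces the table to be an ellipse \cite{ADK16,KS18,Kov21}. The preprints \cite{OAI26} obtain this conclusion without closeness, from a continuous foliation of a whole collar of the boundary. Theorem \ref{thm_B}(ii) gives information on each single period. It implies that a table satisfying its hypotheses has a caustic formed by $q$-trajectories for only finitely many $q$.

The analysis of complex branches of the boundary, and the special role of quadratic branches, are familiar from the work of Bialy and Mironov \cite{BM17} and of Glutsyuk \cite{Glu21} on polynomial integrals. The use of chord directions as coordinates in Lemma \ref{l_fold} is in the spirit of \cite{BM17}.

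\subsection{The Lazutkin parameter on the complex curve}\label{s_curve}

Let $\X$ be the normalization of $\Gamma$, and let $t$ be a local coordinate centred at a point of $\X$. The tangent direction has a limit as $t\to0$. We take complex linear coordinates $(X,Y)$ with the $X$-axis in this direction. If the direction is not isotropic, we arrange that $\dd s^2=\dd X^2+\dd Y^2$ and call the point \emph{Euclidean}. Otherwise we arrange that $\dd s^2=\dd X\,\dd Y$ and call the point \emph{isotropic}.

The functions $X'(t)$ and $Y'(t)$ have orders $m-1$ and $n-1$, where $m<n$ are non-zero integers. Then $X'Y''-X''Y'$ has order $m+n-3$. The differential
\[
\dd x^6=\mathrm{const}\cdot(X'Y''-X''Y')^4(\dd s/\dd t)^{-6}\,\dd t^6
\]
is meromorphic on $\X$. Its order is $6(\nu-1)$, where
\[
\nu=\frac{2n-m}{3}\ \text{ at a Euclidean point},\qquad
\nu=\frac{m+n}{6}\ \text{ at an isotropic point}.
\]
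If $\nu>0$, we can choose $t$ so that $\dd x^6=(\dd (t^\nu))^6$.

\begin{definition}
A point of $\X$ is \emph{ordinary} if it is Euclidean with $(m,n)=(1,2)$ or $(-1,1)$. It is a \emph{fold} if it is isotropic with $(m,n)=(1,2)$. It is \emph{remote} if $\nu\le0$. All other points are \emph{singular}.
\end{definition}

Ordinary points have $\nu=1$ and folds have $\nu=1/2$. The points of $\gamma$ are ordinary, and so are all but finitely many points of $\X$. Let $p:\R/\Z\to\X$ be the Lazutkin parametrization.

\begin{lemma}\label{l_strip}
If $\gamma$ is not an ellipse, there is $a\in(0,\infty)$ with the following properties. The map $p$ is holomorphic in $|\im x|<a$, where its values are ordinary points or folds, and it is continuous on the closed strip. Near each point $x_0$ of the closed strip it has the form $t=(x-x_0)^{1/\nu}$ with $\nu>0$. It takes a singular value on the line $\im x=a$.
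\end{lemma}

\begin{proof}
We first show that singular points exist. Let $D=(X'Y''-X''Y')^{-1/3}\,\dd/\dd t$. Up to a constant factor the affine curvature is $\det(D^2\gamma,D^3\gamma)$, and its cube is meromorphic on $\X$. It is holomorphic where $(m,n)=(1,2)$. At any point $D$ is a unit times $t^{1-(m+n)/3}\,\dd/\dd t$, so the affine curvature is $O(|t|^{-2(m+n)/3})$. A non-singular point has $(m,n)=(1,2)$ or $m+n\le0$. Without singular points the affine curvature would be bounded, hence constant, and $\gamma$ would be a conic.

Let $a$ be the half-width of the largest strip in which $p$ is holomorphic with values in ordinary points and folds. Join $\gamma$ to a singular point by a path of ordinary points with finite length in the metric $|\dd x|$. Integrating $\dd x$ along it gives a path of finite length in $\C$. If $a=\infty$, then by analytic continuation $p$ maps the second path to the first, and so takes a singular value. Hence $a<\infty$.

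The metric $|\dd x|$ is complete on the complement of the remote points and $p$ is $1$-Lipschitz. So $p$ extends continuously to the closed strip, with non-remote values. Integrating $(\dd(t^\nu)/\dd x)^6=1$ near $x_0$ gives the local form, after multiplying $t$ by a constant. At ordinary points and folds this form is holomorphic. If there were no singular value on $\im x=a$, there would be none on $\im x=-a$ by conjugation, and $a$ would not be maximal.
\end{proof}

By the local form, $p$ takes non-ordinary values at only finitely many points of the closed strip modulo $\Z$. The \emph{dominant singularities} are the points of the line $\im x=a$ where the value of $p$ is singular.

\subsection{Stokes phenomenon at a singularity}\label{s_stokes}

We show in Lemma \ref{l_local} that near a point with $\nu>0$, in the coordinate $x=t^\nu$,
\begin{equation}\label{eq_F}
f(x,d)=d^4x^{-3}F(t,d/x),
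\end{equation}
where $F$ is holomorphic near the origin. The function $F(0,\cdot)$ depends only on $(m,n)$ and on whether the point is Euclidean or isotropic. The scaling $x=h\xi$, $d=h\eta$ gives
\begin{equation}\label{eq_scaled}
\xi_{k+1}=\xi_k+\eta_k,\qquad
\eta_{k+1}=\eta_k+\eta_k^4\,\xi_k^{-3}F\big((h\xi_k)^{1/\nu},\eta_k/\xi_k\big).
\end{equation}
The case $h=0$ is the \emph{inner equation}. Let $y=-\im\varphi$ be large. By Lemma \ref{l_inner} the inner equation has a unique solution with
\begin{equation}\label{eq_in}
\xi_k=\varphi+k+O(|k|^{-1}),\qquad \eta_k=1+O(k^{-2})\qquad(k\to-\infty),
\end{equation}
and the limits
\begin{equation}\label{eq_bchi}
b(\varphi)=\lim_{k\to+\infty}(\eta_k-1),\qquad
\chi(\varphi)=\lim_{k\to+\infty}(\xi_k/\eta_k-k-\varphi)
\end{equation}
are holomorphic, $1$-periodic, and tend to $0$ as $y\to\infty$. We define $\beta$ and the \emph{Stokes constant} $\theta$ by
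\begin{equation}\label{eq_theta}
b(\varphi)=\beta\,\me^{-2\pi\ii\varphi}+O(\me^{-4\pi y}),\qquad \beta=\frac{2\pi\ii}{3}\,\theta .
\end{equation}

For $n>0$ we put $c=m/n$ if $m>0$, and $c=|m|/(|m|+n)$ if $m<0$. The numerator is the multiplicity of the branch and the denominator is its intersection number with its tangent line.

\begin{theorem}\label{thm_stokes}
At a Euclidean point with $n>0$, $c\le2/3$ and $c\ne1/2$, the Stokes constant is real and non-zero, and it has the sign of $c-1/2$.
\end{theorem}

Under (G) this theorem applies to every singular point. Indeed, if $n<0$, the branch is tangent to the line at infinity and has multiplicity $n-m$. By (G) we have $n=m+1$, and the point is remote. An isotropic point with $n>0$ has an isotropic tangent, so $(m,n)=(1,2)$ or $(-1,1)$, and it is a fold or is remote. A singular Euclidean point with $n>0$ is an inflection, with $c\le1/3$, or an ordinary cusp, with $c=2/3$.

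\subsection{Notation and outline of the proof}

We add to the list $x_1,\dots,x_N$ the points of the line $\im x=a$ that correspond to folds. Their Stokes constants are zero (Section \ref{s_inner}), so $S_q$ does not change. We choose the origin of $x$ so that $p$ is ordinary on the segment $\re x=0$, $|\im x|\le a$, and we order the points so that $0<\tau_1<\dots<\tau_N<1$.

We fix a small $\delta>0$ with the following properties. The map $p$ is ordinary on the corridor $|\re x|\le2\delta$, $|\im x|\le a$. The discs $|x-x_j|\le5\delta$ lie in the domains of \eqref{eq_F}. Modulo $\Z$, they are disjoint from each other, from the corridor, from the real axis and from the remaining folds. We write $L=\lfloor\delta q\rfloor$. The period $q$ is always large, and constants are independent of $q$.

Section \ref{s_map} continues the billiard map to the strip. Section \ref{s_match} compares the passage near $x_j$ with the inner equation, and Section \ref{s_const} proves Theorem \ref{thm_stokes}. In Section \ref{s_split} we define a splitting function $\Theta$ whose real zeros are the vertices of the $q$-trajectories, and we compute it at distance $O(q^{-1}\log q)$ from the line $\im x=a$. Sections \ref{s_sharp} and \ref{s_asym} carry this information to the real axis. Section \ref{s_cancel} treats the periods for which $S_q$ is small.

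\section{The billiard map in the complex domain}\label{s_map}

Let $\mu(t,t')$ be the slope of a chord in the coordinates $(X,Y)$. At a vertex $t$ with neighbours $t_\pm$, put $\mu_\pm=\mu(t,t_\pm)$ and $\mu_0=\mu(t,t)$. In Euclidean and in isotropic coordinates, respectively, the reflection law reads
\begin{equation}\label{eq_law}
\arctan\mu_-+\arctan\mu_+=2\arctan\mu_0,\qquad \mu_-\mu_+=\mu_0^2 .
\end{equation}

\subsection{Local form of the map}

\begin{lemma}\label{l_local}
Near an ordinary point, $f$ is holomorphic for small $d$ and $f=O(d^4)$. Near any point with $\nu>0$ it has the form \eqref{eq_F}. With $\rho_k=(\xi_{k+1}/\xi_k)^{1/\nu}$ and
\[
\mathcal P(\rho)=\frac{m(\rho^n-1)}{n(\rho^m-1)},
\]
the inner equation is $\mathcal P(1/\rho_k)+\mathcal P(\rho_{k+1})=2$ at a Euclidean point, and $\mathcal P(1/\rho_k)\,\mathcal P(\rho_{k+1})=1$ at an isotropic point.
\end{lemma}

\begin{proof}
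At an ordinary point of type $(1,2)$ the function $\arctan\mu(t,t')$ is holomorphic, with non-zero derivative in $t'$. For type $(-1,1)$ the slope is $tt'$ times a unit, so $t^{-1}\arctan\mu(t,t')$ has these properties. In both cases the implicit function theorem solves \eqref{eq_law} for $t_+$. The Taylor coefficients of $f$ in $d$ of order at most three vanish on $\gamma$. The set of ordinary points is connected, and different branches of $x$ differ by affine changes. Hence these coefficients vanish at all ordinary points.

At any point, $\mu(t,\rho t)/\mu(t,t)$ is holomorphic near $(t,\rho)=(0,1)$. It equals $1$ for $\rho=1$ and $\mathcal P(\rho)$ for $t=0$, and $\mathcal P'(1)=(n-m)/2\ne0$. Also $\mu_0$ vanishes at $t=0$. Divide \eqref{eq_law} by $\mu_0$ or by $\mu_0^2$, respectively. We get a holomorphic equation in $(t,t_-/t,t_+/t)$, which for $t=0$ is the one in the statement and which can be solved for $t_+/t$. So $f/x$ is a holomorphic function of $(t,d/x)$. By the first part it is divisible by $(d/x)^4$.
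\end{proof}

\subsection{Passage through a fold}

\begin{lemma}\label{l_fold}
Let $p(x_0)$ be a fold. There is a map $\tilde T$ of the form \eqref{eq_T}, holomorphic for small $d$ over a disc centred at $x_0$, with the following property. Over each annulus around $x_0$ in this disc, and for small $d$, the map $T$ is conjugate to $\tilde T$ by a holomorphic change
\[
\tilde x=x+d/2+O(d^2),\qquad \tilde d=d+O(d^3).
\]
\end{lemma}

\begin{proof}
The slope of the tangent is a local coordinate on $\X$. At $p(x)$ it equals $u(x)^2$, where $u$ is univalent and $u(x_0)=0$. The slope of a chord is a symmetric holomorphic function $M$ of the tangent slopes at its ends, with $M(\mu,\mu)=\mu$.

Over an annulus, let $u_k$ be the square root of the slope of the $k$th chord that is close to the values of $u$ at its ends. By \eqref{eq_law}, the tangent slope at the vertex between two chords is $u_{k-1}u_k$. Thus
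\[
u_k=u_k^{-1}M(u_{k-1}u_k,u_ku_{k+1})=\tfrac12(u_{k-1}+u_{k+1})+\text{terms of order at least }3 .
\]
The right-hand side is holomorphic near the origin, and the equation can be solved there for $u_{k+1}$. This defines $\tilde T$ on the whole disc, in the variables $\tilde x=u^{-1}(u_k)$ and $\tilde d=u^{-1}(u_{k+1})-\tilde x$.

Over the annulus, $\tilde x$ is a symmetric function of $x$ and $x+d$ which equals $x$ for $d=0$. This gives the stated change of variables, and it shows that the increment of $\tilde d$ is $O(\tilde d^4)$ there. The Taylor coefficients of this increment are holomorphic in the disc, so the same holds in the disc.
\end{proof}

Near the folds inside the strip we iterate $\tilde T$ instead of $T$. The result does not depend on where in the annulus we change coordinates. Each passage costs $O(d^2)$ in $x$ and $O(d^3)$ in $d$, since the two shifts by $d/2$ cancel. Summing the increments in \eqref{eq_T} gives the following.

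\begin{corollary}\label{c_free}
Let $d=q^{-1}+O(q^{-2})$ and $0\le k\le q$. Suppose that the segment $[x,x+k/q]$ lies in the strip at a fixed positive distance from the points $x_j$ and $\bar x_j$ modulo $\Z$. Suppose also that its ends are at a fixed positive distance from the folds. Then $T^k$ is holomorphic near $(x,d)$ and
\[
T^k(x,d)=\big(x+kd+O(q^{-2}),\;d+O(q^{-3})\big).
\]
\end{corollary}

\section{The inner equation and complex matching}\label{s_match}

We fix one point $x_j$ and a large $R$. Let
\[
|qh-1|\le\tfrac14,\qquad |\re\varphi|\le4,\qquad R\le y=-\im\varphi\le L .
\]
We consider the solution of \eqref{eq_scaled} with $(\xi_{-L},\eta_{-L})=(\varphi-L,1)$. The power $(h\xi)^{1/\nu}$ is continued from the lower half-plane. We put
\[
b_q(\varphi,h)=\eta_L-1,\qquad \chi_q(\varphi,h)=\xi_L/\eta_L-L-\varphi .
\]

\subsection{Solutions of the inner equation}\label{s_inner}

\begin{lemma}\label{l_apriori}
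This solution exists for $-L\le k\le L+1$ and is holomorphic in $(\varphi,h)$. It satisfies
\begin{gather}
|\eta_{k+1}-\eta_k|\le C|\varphi+k|^{-3},\qquad |b_q|\le Cy^{-2},\qquad|\chi_q|\le Cy^{-1},\label{eq_ap1}\\
|\eta_k-1|\le C|\varphi+k|^{-2},\qquad|\xi_k-\varphi-k|\le C|\varphi+k|^{-1}\qquad(k\le0).\label{eq_ap2}
\end{gather}
\end{lemma}

\begin{proof}
As long as $|\eta_k|\le2$ and $|\xi_k-\varphi-k|\le|\varphi+k|/2$, the arguments of $F$ stay in its domain and the first inequality holds. Note that $|\varphi+k|$ is comparable to $y+|k|$. Summing once and twice gives \eqref{eq_ap2} and, for all $k$,
\[
|\eta_k-1|\le Cy^{-2},\qquad |\xi_k-\varphi-k|\le Cy^{-2}|\varphi+k| .
\]
For large $R$ this closes the induction. The quantity $\xi_k-k\eta_k$ starts at $\varphi$ and has increments $-(k+1)(\eta_{k+1}-\eta_k)$. Their absolute values have sum $O(y^{-1})$, which gives the bound for $\chi_q$.
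\end{proof}

\begin{lemma}\label{l_inner}
For $y>R$ the inner equation has a unique solution with \eqref{eq_in}. The limits \eqref{eq_bchi} exist locally uniformly, are holomorphic and $1$-periodic, and tend to $0$ as $y\to\infty$. Moreover $b_q(\varphi,1/q)\to b(\varphi)$ as $q\to\infty$.
\end{lemma}

\begin{proof}
For two solutions let $E_K=\sup_{k\le-K}(|\xi_k-\tilde\xi_k|+|k|\,|\eta_k-\tilde\eta_k|)$, which is finite. For $k\le-K$ their increments of $\eta$ differ by at most $Ck^{-4}E_K$. Summing twice gives $E_K\le CK^{-2}E_K$. So $E_K=0$ for large $K$, and the solutions coincide.

By Lemma \ref{l_apriori} and Montel's theorem, the solutions with $h=1/q$ have subsequential limits as $q\to\infty$. These solve the inner equation and obey the same estimates, so the whole sequence converges. The first inequality in \eqref{eq_ap1} controls the tails as $k\to+\infty$, uniformly in $q$. This gives the limits \eqref{eq_bchi}, their decay, and $b_q\to b$. Uniqueness gives $\xi_k(\varphi+1)=\xi_{k+1}(\varphi)$, which extends the solution to all $\re\varphi$ and proves periodicity.
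\end{proof}

At a fold $\mathcal P(\rho)=(1+\rho)/2$, and substitution shows that the solution is given by $\xi_k^2=(\varphi+k)^2-1/4$. Hence $b=0$ and $\theta=0$ there.

\subsection{Matching}

\begin{lemma}\label{l_match}
There are numbers $\beta_q\to\beta$ such that, for $h=q^{-1}+O(q^{-2})$, $|\re\varphi|\le2$ and $R+2\le y\le L$,
\begin{align*}
b_q(\varphi,h)&=\big(\beta_q+O(q^{-1})\big)\me^{-2\pi\ii\varphi}+O\big(\me^{-4\pi y}+q^{-4/3}\big),\\
\chi_q(\varphi,h)&=O\big(\me^{-2\pi y}+q^{-2/3}\big).
\end{align*}
\end{lemma}

\begin{proof}
For $y\ge q^{2/3}$ the claim follows from \eqref{eq_ap1}.

We first show that $b_q$ and $\chi_q$ are almost periodic in $\varphi$. Let $|qh-1|\le1/8$. Shift the solution by one step and divide it by $\eta_{-L+1}=1+O(q^{-3})$. The result is the solution with parameters
\[
h'=h\big(1+O(q^{-3})\big),\qquad\varphi'=\varphi+1+O(q^{-2}).
\]
The last step changes $\eta$ by $O(q^{-3})$ and $\xi/\eta$ by $1+O(q^{-2})$. So the values of $b_q$ and $\chi_q$ at $(\varphi',h')$ and at $(\varphi,h)$ differ by $O(q^{-2})$. Let $u$ denote $b_q(\cdot,h)$ or $\chi_q(\cdot,h)$. Cauchy estimates in $\varphi$ and $h$ give
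\begin{equation}\label{eq_almost}
u(\varphi+1)-u(\varphi)=O(q^{-2})
\end{equation}
when both points have real part in $[-3,3]$ and $R+1\le y\le L-1$.

Now let $R+2\le y\le q^{2/3}$. By the residue theorem
\[
u(\varphi)=\oint\frac{u(\sigma)\,\dd\sigma}{\me^{-2\pi\ii(\sigma-\varphi)}-1},
\]
taken clockwise around the rectangle $|\re(\sigma-\varphi)|\le1/2$, $R+1\le-\im\sigma\le q^{2/3}+1$. The kernel is periodic and is bounded on the contour. By \eqref{eq_almost} the two vertical sides contribute $O(q^{-4/3})$ together. By \eqref{eq_ap1} the bottom side contributes $O(q^{-4/3})$ for $b_q$ and $O(q^{-2/3})$ for $\chi_q$.

With an error $O(q^{-2})$ we replace the top side by $J=[-\frac12,\frac12]-\ii(R+1)$. There the kernel is $\me^{2\pi\ii(\sigma-\varphi)}+O(\me^{-4\pi y})$. This proves both estimates, with the coefficient
\[
\beta_q(h)=\int_Jb_q(\sigma,h)\me^{2\pi\ii\sigma}\dd\sigma
\]
in the first one. This coefficient is bounded and holomorphic in $h$. Hence it differs from $\beta_q:=\beta_q(1/q)$ by $O(q^{-1})$ when $h=q^{-1}+O(q^{-2})$. Lemma \ref{l_inner} gives $\beta_q\to\beta$.
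\end{proof}

\section{The Stokes constant}\label{s_const}

This section proves Theorem \ref{thm_stokes}. The identity
\[
\frac{\rho^{n-m}-1}{\rho^{-m}-1}=1-\frac{\rho^n-1}{\rho^m-1}
\]
shows that the Euclidean types $(m,n)$ and $(-m,n-m)$ have the same inner equation. They also have the same $\nu$ and $c$. So we assume that $0<m<n$ and $c=m/n$.

\subsection{Reduction to one dimension}

\begin{lemma}\label{l_area}
We have $(1+b)^3(1+\chi')=1$. Hence $\chi(\varphi)=\theta\me^{-2\pi\ii\varphi}+O(\me^{-4\pi y})$.
\end{lemma}

\begin{proof}
Consider the curve $X=\xi^{m/\nu}$, $Y=\xi^{n/\nu}$. The inner equation says that the tangent slope at a vertex is the mean of the slopes of the two adjacent chords. Let
\[
\mathcal S(\xi,\hat\xi)=(\hat Y-Y)^2/(\hat X-X),
\]
which is homogeneous of degree $3$. If $\mu$ is the slope of the chord and $\mu_0,\hat\mu_0$ are the tangent slopes at its ends, then
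\[
\mathcal S_X=-\mu(2\mu_0-\mu),\qquad \mathcal S_{\hat X}=\mu(2\hat\mu_0-\mu),\qquad
\mathcal S_{X\hat X}=\frac{2(\hat\mu_0-\mu)(\mu-\mu_0)}{\hat X-X}.
\]
So solutions satisfy $\partial_2\mathcal S(\xi_{k-1},\xi_k)+\partial_1\mathcal S(\xi_k,\xi_{k+1})=0$. The mixed derivative is homogeneous of degree $1$ and has a simple zero on the diagonal. Hence $\partial_1\partial_2\mathcal S(\xi,\xi+\eta)=c_0\eta(1+O(\eta/\xi))$ with $c_0\ne0$.

Both $\partial_\varphi\xi_k$ and, by scaling, $\xi_k$ solve the variational equation. Their Wronskian
\[
\partial_1\partial_2\mathcal S(\xi_k,\xi_{k+1})\;\eta_k^2\;\partial_\varphi(\xi_k/\eta_k)
\]
is therefore independent of $k$. Its limits as $k\to-\infty$ and $k\to+\infty$ are $c_0$ and $c_0(1+b)^3(1+\chi')$. The second claim follows from \eqref{eq_theta}.
\end{proof}

Put $\sigma=n\log\rho$ and $P=\mathcal P(\rho)=c(\me^\sigma-1)/(\me^{c\sigma}-1)$. Let $\iota$ be the involution near $P=1$ that corresponds to $\sigma\mapsto-\sigma$. In the variable $P_k=\mathcal P(\rho_k)$ the inner equation becomes
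\[
P_{k+1}=g(P_k),\qquad g=2-\iota .
\]
A direct computation gives $\iota P=\me^{-(1-c)\sigma}P$ and $\iota P-c=\me^{-\sigma}(P-c)$. Thus $\iota$ preserves
\[
V(P)=\log P-(1-c)\log\frac{P-c}{1-c},\qquad V'(P)=\frac{c(P-1)}{P(P-c)} .
\]

Near $P=1$ we use the coordinate
\[
\omega=\frac{n}{\nu\sigma}=\frac1{\log(1+\eta/\xi)}=\frac\xi\eta+\frac12+O(\eta/\xi).
\]
It is real for real $P$ and has a simple pole with positive residue at $P=1$. We have $\omega\circ\iota=-\omega$, and \eqref{eq_scaled} gives $\omega\circ g=\omega+1+O(\omega^{-2})$. For large $|\im\omega|$ the Fatou coordinates
\[
\Phi^\pm=\lim_{k\to\pm\infty}(\omega\circ g^k-k)=\omega+O(|\im\omega|^{-1})
\]
exist and are univalent in each of the two half-planes. Since $\iota g\iota=g^{-1}$,
\begin{equation}\label{eq_rev}
\Phi^-(P)=-\Phi^+(\iota P)=1-\Phi^+(2-P).
\end{equation}
For the solution \eqref{eq_in} we have $\Phi^-(P_0)=\varphi+\frac12$ and $\Phi^+(P_0)=\varphi+\frac12+\chi(\varphi)$. By Lemma \ref{l_area}, with $\zeta=\Phi^-(P)$,
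\begin{equation}\label{eq_horn}
\Phi^+(P)-\Phi^-(P)=-\theta\,\me^{-2\pi\ii\zeta}+O(\me^{4\pi\im\zeta})\qquad(\im\zeta\to-\infty).
\end{equation}

\subsection{Continuation of the Fatou coordinate}

We take principal logarithms in $V$, and write $v=\im V$ and $c_*=\min(c,1-c)$. Seen from the upper half-plane, $V$ is monotone on each of the intervals
\[
(-\infty,0),\qquad(0,c),\qquad(c,1),\qquad(1,\infty).
\]
It maps the first onto the line $\im V=c\pi$, the second onto the line $\im V=-(1-c)\pi$, and each of the last two onto $(0,\infty)$. So $V$ is the Schwarz--Christoffel map of the upper half-plane onto
\[
\{-(1-c)\pi<\im V<c\pi\}\setminus[0,\infty).
\]
It maps the lower half-plane onto the conjugate domain. Hence it maps each of
\[
\Omega=\{\im P>0,\ 0<v<c_*\pi\},\qquad \Omega'=\{\im P<0,\ 0<v<c_*\pi\}
\]
conformally onto the strip $0<\im V<c_*\pi$.

Therefore $\iota$ continues to the conformal map $(V|_{\Omega'})^{-1}\circ V:\Omega\to\Omega'$. This map is continuous on the closure of $\Omega$ in the Riemann sphere, with $\iota(0)=0$ and $\iota(\infty)=c$. The boundary of $\Omega$ consists of the points $0,1,\infty$ and three arcs.
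\begin{itemize}
\item The interval $(1,\infty)$, which $\iota$ maps onto $(c,1)$.
\item An arc $\ell_0$ from $1$ to $0$ on which $V<0$. On it $\iota P=\bar P$.
\item An arc $\ell_1$ from $0$ to $\infty$ on which $v=c_*\pi$. If $c<1/2$, then $\ell_1=(-\infty,0)$ and $\iota(\ell_1)$ lies in the open lower half-plane. If $c>1/2$, then $\ell_1$ lies in the open upper half-plane and $\iota(\ell_1)=(0,c)$.
\end{itemize}
Let $Q=\{\re P>1,\ \im P>0\}$.

\begin{lemma}\label{l_fatou}
The domain $\Omega$ contains $Q$ and the ray $\re P=1$, $\im P>0$. The function $\Phi^+$ continues holomorphically to $\Omega$, is continuous on its closure except at $P=1$, and satisfies $\Phi^+\circ g=\Phi^+ +1$ there. It is real on $(1,\infty)$, and $\im\Phi^+<0$ in $Q$.
\end{lemma}

\begin{proof}
Let $P=1+u$ with $\re u\ge0$ and $\im u>0$. The function $s\mapsto\arg(1+su)$ has derivative $\im u/|1+su|^2$, so it is increasing and strictly concave for $s\ge0$. Since
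\[
v=\arg(1+u)-(1-c)\arg\Big(1+\frac u{1-c}\Big),
\]
we get $0<v<c\arg P<c\pi/2$. As $c\le2/3$, we have $c/2\le c_*$. This proves the first claim.

By conjugation, $v<0$ when $\re P\ge1$ and $\im P<0$. So the closure of $\Omega'$, with the point $1$ removed, lies in $\re P<1$. Hence $g$ maps $\Omega$ into $Q$, and it maps the boundary of $\Omega$, except for $1$, into $Q\cup(1,\infty)$. By reflection $g$ is a holomorphic self-map of the half-plane $\re P>1$.

The orbit of a real point slightly larger than $1$ converges to $1$. By the Schwarz--Pick lemma every orbit in the half-plane stays at a bounded hyperbolic distance from it. So all orbits converge to $1$ non-tangentially and locally uniformly, and the limit defining $\Phi^+$ exists in the whole half-plane. It is real on $(1,\infty)$. Since $\im\omega<0$ in $Q$ near $1$, we have $\im\Phi^+\le0$ in $Q$. The inequality is strict because $\Phi^+$ is not constant. The formula $\Phi^+=\Phi^+\circ g-1$ gives the extension to the closure of $\Omega$.
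\end{proof}

\subsection{The sign of the Stokes constant}

\begin{proof}[Proof of Theorem \ref{thm_stokes}]
The ray $\re P=1$ cuts the simply connected domain $\Omega$ into two components, $Q$ and $E=\Omega\cap\{\re P<1\}$. The boundary of $E$ is formed by this ray, $\ell_0$ and $\ell_1$. On $E$ we consider the harmonic function
\[
w(P)=\im\Phi^+(P)-\im\Phi^+(2-\bar P)=\im\Phi^+(2-\iota P)-\im\Phi^+(2-\bar P).
\]

Near $P=1$ the arc $\ell_0$ is given by $\re\omega=0$, because $V$ is a real even function of $\sigma$. The ray is fixed by the map $P\mapsto2-\bar P=g(\iota\bar P)$, so it is given by $\re\omega=\frac12+O(|\omega|^{-2})$. In the coordinate $\zeta$, the end of $E$ at $P=1$ is thus asymptotic to the half-strip $0<\re\zeta<\frac12$, $\im\zeta\to-\infty$. There \eqref{eq_rev} and \eqref{eq_horn} give
\begin{equation}\label{eq_w}
w=\im(\Phi^+-\Phi^-)=-\im\big(\theta\,\me^{-2\pi\ii\zeta}\big)+O(\me^{4\pi\im\zeta}).
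\end{equation}
In particular $w$ is continuous on the closure of $E$ in the sphere.

The first expression for $w$ vanishes on the ray, and the second vanishes on $\ell_0$. Let $P\in\ell_1$. If $c<1/2$, then $2-\bar P\in(1,\infty)$ and $2-\iota P\in Q$, so $w(P)<0$. If $c>1/2$, then $2-\iota P\in(1,\infty)$ and $2-\bar P\in Q$, so $w(P)>0$. By the maximum principle, $(c-\frac12)w>0$ throughout $E$.

For large $R'$ the domain $E$ contains the closed half-strip $|\re\zeta-\frac14|\le\frac15$, $\im\zeta\le-R'$. Applying the maximum principle in it, we get
\[
(c-\tfrac12)\,w\ge c_1\,\me^{5\pi\im\zeta/2}\cos\tfrac{5\pi}2\big(\re\zeta-\tfrac14\big)
\]
for some $c_1>0$. Since $5\pi/2<4\pi$, formula \eqref{eq_w} forces $\theta\ne0$. Along $\ell_0$ we have $w=0$ and $\re\zeta\to0$, so $\theta$ is real. On the line $\re\zeta=\frac14$ the leading term of \eqref{eq_w} is $\theta\me^{2\pi\im\zeta}$, which gives the sign.
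\end{proof}

\section{The splitting function}\label{s_split}

\subsection{One turn around the table}

Let $\beta_{j,q}\to\beta_j$ be the numbers of Lemma \ref{l_match} for the point $x_j$. For a small fixed $\varepsilon_0>0$ we put
\[
\varepsilon(x)=q\,\me^{-2\pi q(a-|\im x|)},\qquad
\mathcal R=\{x:\ |\re x|\le\delta,\ \varepsilon(x)\le\varepsilon_0\}.
\]
We write $d=q^{-1}+Iq^{-2}$ and use $(x,I)$ as coordinates.

We compare $T^q$ with a free motion that receives one kick at each $x_j$. For $x\in\mathcal R$ with $\im x\ge0$, let $\tau_0=\re x$, $\tau_{N+1}=\tau_0+1$, $\psi_0=qx$, $I_0=I$, and
\begin{equation}\label{eq_kick}
\begin{aligned}
\psi_j&=\psi_{j-1}+(\tau_j-\tau_{j-1})I_{j-1}, && 1\le j\le N+1,\\
I_j&=I_{j-1}+q\beta_{j,q}\,\me^{-2\pi\ii(\psi_j-qx_j)}, && 1\le j\le N .
\end{aligned}
\end{equation}

\begin{lemma}\label{l_turn}
For $x\in\mathcal R$ and $|I|\le1$ we have
\[
T^q(x,I)=\Big(x+1+\frac{I+A(x,I)}q,\ I+B(x,I)\Big),
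\]
where $A$ and $B$ are holomorphic and real for real arguments. For $\im x\ge0$,
\[
I+A=\psi_{N+1}-\psi_0+O(q^{-1/3}),\qquad I+B=I_N+O(q^{-1/3}).
\]
In particular $|A|,|B|\le C(\varepsilon(x)+q^{-1/3})$ in $\mathcal R$.
\end{lemma}

\begin{proof}
By conjugation we may assume $\im x\ge0$. The kicks in \eqref{eq_kick} are $O(\varepsilon(x))$. So for small $\varepsilon_0$ all $|I_j|$ and $|\psi_j-\psi_0|$ are at most $1.1$.

Write the $k$th vertex of the orbit as $(k+\psi)/q$. By Corollary \ref{c_free}, a flight of $k$ steps away from the $x_j$ adds $kI/q+O(q^{-1})$ to $\psi$ and $O(q^{-1})$ to $I$. Let $y_0=q(a-\im x)$. If $y_0\ge L/2$, the whole orbit is such a flight and the kicks are exponentially small, so the claim holds.

Let $y_0<L/2$, and let $k_j$ be an integer nearest to $q(\tau_j-\tau_0)$. We treat the steps from $k_j-L$ to $k_j+L$ by Lemma \ref{l_match}, arguing by induction on $j$. Let $(\psi,I)$ be the values at step $k_j-L$. That point has $d=h=q^{-1}+Iq^{-2}$ and position $x_j+h(\varphi-L)$, where
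\[
\varphi=L+\frac{k_j-L+\psi-qx_j}{1+I/q}=k_j+\psi+\frac{LI}q-qx_j+O\Big(\frac{y_0}q\Big).
\]
For small $\delta$ we have $|\re\varphi|\le2$ and $y=y_0+O(1)$. Also $\me^{-2\pi y}=O(q^{-1})$. By Lemma \ref{l_match} the passage adds to $I$ the amount
\[
q^2h\,b_q=q\beta_{j,q}\me^{-2\pi\ii\varphi}+O(q^{-1/3}).
\]
If $y_0\le q^{2/3}$, then $\varphi=k_j+\psi_j-qx_j+O(q^{-1/3})$, and this is the $j$th kick up to $O(q^{-1/3})$. If $y_0>q^{2/3}$, both this amount and the kick are $O(q^{-1/3})$.

At the exit the step is $h^+=h(1+b_q)$ and the position is $x_j+h^+(\varphi+L+\chi_q)$. So the displacement during the passage is
\[
Lh+Lh^++h\,O(|\varphi b_q|+|\chi_q|)=Lh+Lh^++O(q^{-4/3}).
\]
Up to $O(q^{-1/3})$ in $\psi$, this is a free flight of $L$ steps before the kick and $L$ steps after it. This completes the induction.
\end{proof}

We fix $\varepsilon_0$ so that $|A|,|B|\le1/10$. By Rouch\'e's theorem the equation $I+A(x,I)=0$ has a unique root $I(x)$ in the unit disc. It is holomorphic in $\mathcal R$. We define the \emph{splitting function}
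\[
\Theta(x)=B(x,I(x)).
\]
Both $I(x)$ and $\Theta(x)$ are real for real $x$, and both are $O(\varepsilon(x)+q^{-1/3})$. For $I=I(x)$ the differences $\psi_j-\psi_0$ obey the same bound. Hence, for $\im x\ge0$,
\begin{equation}\label{eq_top}
\Theta(x)=\varepsilon_*B_q\,\me^{-2\pi\ii qx}+O\big(\varepsilon(x)^2+q^{-1/3}\big),
\end{equation}
where
\[
\varepsilon_*=q\,\me^{-2\pi aq},\qquad
B_q=\sum_j\beta_{j,q}\me^{2\pi\ii q\tau_j}=\frac{2\pi\ii}3S_q+o(1).
\]

\subsection{Real zeros and lengths}

For real $x\in[-\delta,\delta]$, let $W(x)$ be the length of the $q$ chords of the orbit of $(x,I(x))$. They form a closed polygon that obeys the reflection law except possibly at $x$.

\begin{lemma}\label{l_real}
The real zeros of $\Theta$ are the vertices of the $q$-trajectories in $[-\delta,\delta]$. The steps of a $q$-trajectory are $q^{-1}+O(q^{-3})$, and
\begin{equation}\label{eq_W}
W'(x)=-\frac{\Lambda^3}{4q^3}\,\Theta(x)\big(1+O(q^{-1})\big).
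\end{equation}
Let $x_*<x_*'$ be consecutive vertices of a $q$-trajectory in $[-\frac34\delta,\frac34\delta]$. Then the $q$-trajectories correspond bijectively to the zeros of $\Theta$ in $[x_*,x_*')$, and $\Delta_q$ is the oscillation of $W$ on $[x_*,x_*']$.
\end{lemma}

\begin{proof}
A $q$-trajectory has a step that is at most $1/q$. By \eqref{eq_T} all its steps differ from that one by $O(q^{-3})$, and their sum is $1$. So $I=O(q^{-1})$ at each vertex $x$. By uniqueness $I=I(x)$, and $\Theta(x)=0$. The converse is clear from the definition of $\Theta$.

The angle between the chord $(x,d)$ and the tangent at $x$ is $\alpha(x,d)=\frac12\Lambda\kappa^{1/3}d+O(d^2)$. Let $d(x)=q^{-1}+I(x)q^{-2}$. The first variation of length gives
\[
W'(x)=\Lambda\kappa^{-2/3}\big(\cos\alpha(x,d(x)+q^{-2}\Theta(x))-\cos\alpha(x,d(x))\big),
\]
and \eqref{eq_W} follows.

By a Cauchy estimate the map $x\mapsto x+d(x)$ is increasing on $[-\frac45\delta,\frac45\delta]$. So each $q$-trajectory has exactly one vertex in $[x_*,x_*')$. The ends of this interval are critical points of $W$. Hence both extrema of $W$ on it are attained at zeros of $\Theta$.
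\end{proof}

\section{Sharper bounds}\label{s_sharp}

We put $G(\psi)=\Theta(\psi/q)$ and define $H$ by
\[
\varepsilon_*\me^{2\pi H}=q^{-1/6}.
\]
At the height $\im\psi=H$ the error in \eqref{eq_top} is $O(q^{-1/3})$, which is smaller than the scale $q^{-1/6}$ of the main term. We work in the rectangle
\[
\mathcal M=\{|\re\psi|\le\delta q,\ |\im\psi|\le H+2\}.
\]
There $G$, $I(x)$, $A$ and $B$ are all $O(q^{-1/6})$.

\subsection{Approximate periodicity}

The error in the next lemma is proportional to $G$ itself. This is what allows us to reach exponentially small quantities.

\begin{lemma}\label{l_per}
If the disc $|\sigma-\psi|\le2$ lies in $\mathcal M$, then
\[
|G(\psi+1)-G(\psi)|\le Cq^{-7/6}\max_{|\sigma-\psi|\le2}|G(\sigma)| .
\]
\end{lemma}

\begin{proof}
Let $x=\psi/q$ and $(x',I')=T(x,I(x))$. Since $T$ commutes with $T^q$ and $\partial_df=O(q^{-3})$,
\[
T^q(x',I')=T\big(x+1,I(x)+\Theta(x)\big)=\Big(x'+1+\frac{\Theta(x)}{q^2},\ I'+\Theta(x)\big(1+O(q^{-3})\big)\Big).
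\]
Thus $I'+A(x',I')=\Theta(x)/q$ and $B(x',I')=\Theta(x)(1+O(q^{-3}))$. For $|I|\le1/2$ the derivatives $\partial_IA$ and $\partial_IB$ are $O(q^{-1/6})$. Hence $|I(x')-I'|\le2|\Theta(x)|/q$, and
\[
\Theta(x')=\Theta(x)\big(1+O(q^{-7/6})\big).
\]
Finally $qx'=\psi+1+O(q^{-7/6})$, and a Cauchy estimate for $G'$ ends the proof.
\end{proof}

\subsection{An upper bound with the exact exponent}

Let $|\re\psi|\le\delta q-3$ and $|\im\psi|\le H-1$. By the residue theorem
\begin{equation}\label{eq_cauchy}
G'(\psi)=\frac1{2\pi\ii}\oint\frac{\pi^2\,G(\sigma)}{\sin^2\pi(\sigma-\psi)}\,\dd\sigma,
\end{equation}
taken counterclockwise around the rectangle $|\re(\sigma-\psi)|\le1/2$, $|\im\sigma|\le H$. The kernel is periodic and is $O(\me^{-2\pi|\im(\sigma-\psi)|})$ on the contour.

\begin{lemma}\label{l_upper}
Fix $K>2\pi a/\delta$ and let $\varpi(\psi)=\me^{2\pi|\im\psi|+K|\re\psi|}$. Then $|G|\le C\varepsilon_*\varpi$ in $\mathcal M$. The two vertical sides in \eqref{eq_cauchy} contribute $O(q^{-1/6}\varepsilon_*\varpi(\psi))$ together.
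\end{lemma}

\begin{proof}
Let $M=\max_{\mathcal M}|G|/\varpi$. If $|\im\psi|\ge H-1$ or $|\re\psi|\ge\delta q-4$, the bound $G=O(q^{-1/6})$ already gives $|G|/\varpi\le C\varepsilon_*$.

In \eqref{eq_cauchy} the horizontal sides contribute at most
\[
Cq^{-1/6}\me^{-2\pi(H-|\im\psi|)}\le C\varepsilon_*\varpi(\psi).
\]
By Lemma \ref{l_per}, and since $H=O(q)$, the vertical sides contribute at most
\[
Cq^{-7/6}M\me^{K|\re\psi|}\int_{-H}^H\me^{2\pi|s|-2\pi|s-\im\psi|}\dd s\le Cq^{-1/6}M\varpi(\psi).
\]

Let $|\re\psi|\le\delta q-4$ and $|\im\psi|\le H-1$. By Birkhoff's theorem and Lemma \ref{l_real}, $G$ has a real zero within distance $1$ of $\re\psi$. We integrate $G'$ from this zero, first horizontally and then vertically. This gives $|G(\psi)|\le C(\varepsilon_*+q^{-1/6}M)\varpi(\psi)$.

Altogether $M\le C\varepsilon_*+Cq^{-1/6}M$. So $M=O(\varepsilon_*)$, and both claims follow.
\end{proof}

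\section{Asymptotic formula for the splitting}\label{s_asym}

\subsection{The first Fourier coefficient}

\begin{lemma}\label{l_first}
There is a real number $g_q$ such that, for complex $\psi$ with $|\psi|\le4$,
\[
G(\psi)=g_q+\varepsilon_*\big(B_q\me^{-2\pi\ii\psi}+\bar B_q\me^{2\pi\ii\psi}+O(q^{-1/6})\big).
\]
\end{lemma}

\begin{proof}
On the top side of the contour in \eqref{eq_cauchy}, formula \eqref{eq_top} gives
\[
G(\sigma)=\varepsilon_*\me^{-2\pi\ii\sigma}\big(B_q+O(q^{-1/6})\big).
\]
On that side we also have
\[
\frac{\pi^2}{\sin^2\pi(\sigma-\psi)}=-4\pi^2\me^{2\pi\ii(\sigma-\psi)}\big(1+O(\me^{-2\pi H})\big).
\]
The side is traversed from right to left, so it contributes $-2\pi\ii\varepsilon_*B_q\me^{-2\pi\ii\psi}+O(q^{-1/6}\varepsilon_*)$. By real symmetry the bottom side contributes $2\pi\ii\varepsilon_*\bar B_q\me^{2\pi\ii\psi}$, with the same error. Lemma \ref{l_upper} bounds the vertical sides. Integrating $G'$ gives the claim.
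\end{proof}

\subsection{The constant term}

We choose consecutive vertices $x_*<x_*'$ of a $q$-trajectory in $[-2/q,2/q]$.

\begin{lemma}\label{l_zero}
We have $g_q=O(q^{-1/6}\varepsilon_*)$.
\end{lemma}

\begin{proof}
The values $W(x_*)$ and $W(x_*')$ are the length of the same trajectory. By \eqref{eq_W} and Lemma \ref{l_upper}, the integral of $G$ over $[qx_*,qx_*']$ is therefore $O(\varepsilon_*/q)$. This interval has length $1+O(q^{-2})$. It remains to integrate the formula of Lemma \ref{l_first} over it.
\end{proof}

\subsection{The lengths of the trajectories}

\begin{proof}[Proof of Theorem \ref{thm_A}]
We combine \eqref{eq_W} with Lemmas \ref{l_first} and \ref{l_zero}. For real $x$ with $|x|\le3/q$,
\[
W'(x)=\frac{\Lambda^3}{6}\,q^{-3}\me^{-2\pi aq}\Big(\re\big(-2\pi\ii q\,S_q\me^{-2\pi\ii qx}\big)+o(q)\Big).
\]
So $W(x)$ is given by \eqref{eq_length} on this interval, and Lemma \ref{l_real} gives \eqref{eq_main}.

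The vertices of a $q$-trajectory have the form $x+k/q+O(q^{-2})$. Hence $\me^{-2\pi\ii qx}$ is the same at all of them up to $O(q^{-1})$, and \eqref{eq_length} holds for every vertex. The product $S_q\me^{-2\pi\ii qx}$ does not depend on the origin of $x$.

Suppose that $|S_q|\ge s$. By Cauchy estimates, $G/\varepsilon_*$ is $C^1$-close on $[-3,3]$ to a sinusoid of period $1$ whose amplitude is bounded below. So $G$ has exactly one zero strictly between its zeros $qx_*$ and $qx_*'$. By Lemma \ref{l_real} there are exactly two $q$-trajectories.
\end{proof}

\section{Periods at which the leading term cancels}\label{s_cancel}

The sum $S_q$ may vanish for infinitely many $q$. This happens, for example, for odd $q$ in a centrally symmetric table. We show that the kicks in \eqref{eq_kick} nevertheless cannot cancel to all orders. We use the following theorem.

\begin{theorem}[Ax \cite{Ax71}]\label{thm_ax}
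Let $u_1,\dots,u_r$, with $r\ge1$, be germs of holomorphic functions of one variable that are linearly independent over $\mathbb Q$ modulo constants. Then the field $\C(u_1,\dots,u_r,\me^{u_1},\dots,\me^{u_r})$ has transcendence degree at least $r+1$ over $\C$.
\end{theorem}

\begin{lemma}\label{l_lower}
Suppose that some $\theta_j$ is non-zero. Then there is $C>0$ such that, for all large $q$,
\[
M_q:=\max_{[-\delta/2,\delta/2]}|\Theta|\ge\me^{-Cq}.
\]
\end{lemma}

\begin{proof}
It suffices to show that every sequence of periods tending to infinity has a subsequence on which such a bound holds. So we assume that $\beta_{j,q}\me^{2\pi\ii q\tau_j}\to v_j$ for each $j$. Some $v_j$ is non-zero.

We subtract $\ii(aq-\frac1{2\pi}\log q)$ from $qx$ and from every $\psi_j$, and keep the notation. For $\psi_0$ in compact subsets of the half-plane $|\me^{-2\pi\ii\psi_0}|<\varepsilon_0$, the system \eqref{eq_kick} converges to
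\[
\psi_j=\psi_{j-1}+(\tau_j-\tau_{j-1})I_{j-1},\qquad I_j=I_{j-1}+v_j\me^{-2\pi\ii\psi_j},
\]
with $\tau_0=0$ and $\tau_{N+1}=1$. By Lemma \ref{l_turn}, $I(x)$ converges to the bounded holomorphic solution $I_0(\psi_0)$ of the equation $\psi_{N+1}=\psi_0$. Likewise $\Theta$ converges to $\Theta_\infty(\psi_0)=I_N-I_0$.

Suppose that $\Theta_\infty\equiv0$. We delete the indices with $v_j=0$ and renumber the others. Then
\[
I_j=\frac{\psi_{j+1}-\psi_j}{\tau_{j+1}-\tau_j}\quad(1\le j<N),\qquad
I_0=I_N=\frac{\psi_1-\psi_N}{1+\tau_1-\tau_N}.
\]
So each $\me^{-2\pi\ii\psi_j}=(I_j-I_{j-1})/v_j$ is a linear combination of the functions $\psi_1,\dots,\psi_N$ of $\psi_0$. Choose among these functions a maximal subset that is linearly independent over $\mathbb Q$ modulo constants. Its size $r$ is at least $1$, because $\psi_1-\psi_0$ is bounded. The field generated over $\C$ by these $r$ functions contains all the $\psi_j$ and all the $\me^{-2\pi\ii\psi_j}$. This contradicts Theorem \ref{thm_ax}.

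Hence $\Theta_\infty\not\equiv0$. Let $a_q$ be the height of the top side of $\mathcal R$. There are points $z_q$ and a constant $c_1>0$ such that
\[
\re z_q=O(q^{-1}),\qquad c_1/q\le a_q-\im z_q=O(q^{-1}),\qquad|\Theta(z_q)|\ge c_1 .
\]
Recall that $|\Theta|\le1$. In the rectangle $|\re x|\le\delta/2$, $0\le\im x\le a_q$, the maximum principle gives
\[
\log|\Theta(x)|\le\log M_q\cdot\cos\frac{\pi\re x}\delta\cdot\frac{\sinh(\pi(a_q-\im x)/\delta)}{\sinh(\pi a_q/\delta)} .
\]
At $x=z_q$ the factor that multiplies $\log M_q$ is at least a positive constant times $1/q$. So $\log M_q\ge-Cq$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_B}]
The statement about the $\theta_j$ follows from Theorem \ref{thm_stokes} and the discussion after it. From now on we use only that some $\theta_j$ is non-zero.

The vector $(S_q,\dots,S_{q+N-1})$ is the image of the vector $(\theta_j\me^{2\pi\ii q\tau_j})_j$ under a fixed invertible Vandermonde matrix. The norm of the latter vector is positive and independent of $q$. Together with \eqref{eq_main} this proves (i).

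The function $\Theta$ is bounded by $1$ in the fixed rectangle $|\re x|\le\delta$, $|\im x|\le a/2$. So $\Theta'$ is uniformly bounded on $[-\frac23\delta,\frac23\delta]$, and $|\Theta|\ge M_q/2$ on a subinterval of length at least $c_2M_q$, with $c_2>0$. By Lemma \ref{l_real}, the values of $W$ on $[-\frac23\delta,\frac23\delta]$ lie between the smallest and the largest length of a $q$-trajectory. Hence \eqref{eq_W} and Lemma \ref{l_lower} give, for some $c_3>0$,
\[
\Delta_q\ge c_3\,q^{-3}M_q^2\ge\me^{-Cq}.
\]

Finally, we apply Jensen's inequality after mapping the same fixed rectangle conformally onto a disc. It shows that $\Theta$ has $O(\log(1/M_q))=O(q)$ zeros in $[-\delta/2,\delta/2]$. Each $q$-trajectory accounts for at least $\delta q/2$ of them, and each zero determines its trajectory. So the number of $q$-trajectories is bounded independently of $q$.
\end{proof}

\begin{thebibliography}{99}

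\bibitem{ADK16} A. Avila, J. De Simoi and V. Kaloshin. An integrable deformation of an ellipse of small eccentricity is an ellipse. \emph{Ann. of Math.} 184 (2016), 527--558.

\bibitem{Ax71} J. Ax. On Schanuel's conjectures. \emph{Ann. of Math.} 93 (1971), 252--268.

\bibitem{BFLS26} I. Baldom\'a, A. Florio, M. Leguil and T. M.-Seara. Chaoticity of generic analytic convex billiards. arXiv:2605.19897.

\bibitem{BM17} M. Bialy and A. E. Mironov. Angular billiard and algebraic Birkhoff conjecture. \emph{Adv. Math.} 313 (2017), 102--126.

\bibitem{Gel99} V. Gelfreich. A proof of the exponentially small transversality of the separatrices for the standard map. \emph{Comm. Math. Phys.} 201 (1999), 155--216.

\bibitem{GL01} V. Gelfreich and V. Lazutkin. Splitting of separatrices: perturbation theory and exponential smallness. \emph{Russian Math. Surveys} 56 (2001), 499--558.

\bibitem{GS01} V. Gelfreich and D. Sauzin. Borel summation and splitting of separatrices for the H\'enon map. \emph{Ann. Inst. Fourier} 51 (2001), 513--567.

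\bibitem{Glu21} A. Glutsyuk. On polynomially integrable Birkhoff billiards on surfaces of constant curvature. \emph{J. Eur. Math. Soc.} 23 (2021), 995--1049.

\bibitem{KS18} V. Kaloshin and A. Sorrentino. On the local Birkhoff conjecture for convex billiards. \emph{Ann. of Math.} 188 (2018), 315--380.

\bibitem{KZ18} V. Kaloshin and K. Zhang. Density of convex billiards with rational caustics. \emph{Nonlinearity} 31 (2018), 5214--5234.

\bibitem{KR25} C. E. Koudjinan and R. Ram\'irez-Ros. High-order persistence of resonant caustics in perturbed circular billiards. arXiv:2503.07488.

\bibitem{Kov21} I. Koval. Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse. arXiv:2111.12171.

\bibitem{Laz73} V. F. Lazutkin. The existence of caustics for a billiard problem in a convex domain. \emph{Math. USSR-Izv.} 7 (1973), 185--214.

\bibitem{MRT16a} P. Mart\'in, R. Ram\'irez-Ros and A. Tamarit-Sariol. On the length and area spectrum of analytic convex domains. \emph{Nonlinearity} 29 (2016), 198--231.

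\bibitem{MRT16b} P. Mart\'in, R. Ram\'irez-Ros and A. Tamarit-Sariol. Exponentially small asymptotic formulas for the length spectrum in some billiard tables. \emph{Exp. Math.} 25 (2016), 416--440.

\bibitem{MM82} S. Marvizi and R. Melrose. Spectral invariants of convex planar regions. \emph{J. Differential Geom.} 17 (1982), 475--502.

\bibitem{Mou16} G. Moutsinas. Splitting of separatrices in a family of area-preserving maps that unfolds a fixed point at the resonance of order three. arXiv:1612.04752.

\bibitem{OAI26} OpenAI. \emph{Continuous phase foliations create analytic caustic collars} and \emph{Rigidity of smooth billiards with a continuous caustic collar}. Preprints, September 2026, github.com/openai/math.

\bibitem{PR13} S. Pinto-de-Carvalho and R. Ram\'irez-Ros. Non-persistence of resonant caustics in perturbed elliptic billiards. \emph{Ergodic Theory Dynam. Systems} 33 (2013), 1876--1890.

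\bibitem{RR06} R. Ram\'irez-Ros. Break-up of resonant invariant curves in billiards and dual billiards associated to perturbed circular tables. \emph{Phys. D} 214 (2006), 78--87.

\bibitem{Vor81} S. M. Voronin. Analytic classification of germs of conformal mappings $(\C,0)\to(\C,0)$ with identity linear part. \emph{Funct. Anal. Appl.} 15 (1981), 1--13.

\end{thebibliography}

\end{document}
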